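# Instance optimality of goal-oriented adaptive FEM for nonsymmetric linear elliptic PDEs with arbitrary bulk parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** The goal-oriented adaptive iteratively symmetrized finite element method (GOAISFEM) of Bringmann, Brunner, Praetorius, and Streitberger is known to have optimal complexity if the bulk parameter $\theta$ of the Dörfler marking lies below a threshold. We remove this threshold: every $0<\theta<1$ is allowed, provided that the solvers are stopped accurately enough. Moreover, a simple rule for a choice left open in the marking step makes the algorithm instance optimal. On each level, the primal and the dual quasi-error are then bounded, up to a constant, by the estimators of any mesh that uses at most a fixed fraction of the bisections. The constants do not depend on the right-hand side or the goal. As a by-product, the standard adaptive method with Dörfler marking is instance optimal for all $0<\theta<1$, all dimensions $d\ge2$, and all polynomial degrees.

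## 1. Introduction

Optimality of an adaptive finite element method (AFEM) has several meanings. *Rate optimality* says that the method attains every algebraic rate that some sequence of meshes attains [BDD04, Ste07, CKNS08, CFPP14]. If this holds with respect to the accumulated work, one speaks of *optimal complexity*. *Instance optimality* [DKS16] strengthens rate optimality: each computed mesh must be as good, up to constants, as the best mesh of comparable size.

We study these properties for a coercive nonsymmetric bilinear form $b$ on $\mathcal X:=H^1_0(\Omega)$ and linear functionals $F,G$. The primal and dual solutions $u^\star,z^\star\in\mathcal X$ satisfy
$$b(u^\star,v)=F(v)\quad\text{and}\quad b(v,z^\star)=G(v)\qquad\text{for all }v\in\mathcal X.\tag{1.1}$$
The error in the quantity of interest $G(u^\star)$ is controlled by the product of the primal and dual errors. Optimal rates for this product go back to [MS09, FPZ16]. For nonsymmetric problems, the GOAISFEM of [BBPS25] combines Dörfler marking [Dör96] with a Zarantonello symmetrization and a contractive algebraic solver. Its optimal complexity is proved there under a condition which implies
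$$\frac{(\theta^{1/2}+\kappa)^2}{(1-\kappa)^2}<\theta^\star<1.\tag{1.2}$$
Here $\kappa<1$ is proportional to the stopping parameter of the symmetrization, and $\theta^\star$ is determined by the stability and reliability constants. The later work [FHMP26] uses preconditioned GMRES and obtains linear convergence for all parameters, but optimal complexity still requires small ones.

The threshold cannot be removed by the axioms of adaptivity alone [DK21]. Recently, Diening and Storn [DS26] proved rate optimality for every $\theta<1$ for the Poisson problem with exact solves. Instance optimality is known in two dimensions for a modified maximum marking [DKS16, KS16], including a goal-oriented version for symmetric problems [IP21]. For standard maximum marking and the Poisson problem, [Li26] proves rate optimality under an interior node property. To our knowledge, instance optimality of Dörfler marking has not been established in any setting, not even for small $\theta$.

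Our first main result, Theorem 5.1, replaces (1.2) by
$$\theta+\kappa^2<1.$$
Under this condition, the product of the primal and dual quasi-errors $\mathrm H$ and $\mathrm Z$ satisfies
$$\sup_{(\ell,k,j)\in\mathcal Q}\mathtt{cost}(\ell,k,j)^{s+t}\,\mathrm H_\ell^{k,j}\mathrm Z_\ell^{k,j}\le C_{\rm opt}\max\{\|u^\star\|_{\mathbb A_s}\|z^\star\|_{\mathbb A_t},\,\mathrm H_0^{0,0}\mathrm Z_0^{0,0}\}.$$
Our second main result, Theorem 6.1, needs no approximation classes. If the marking follows the waiting-list rule of Section 3, then the final iterates on level $\ell$ satisfy
$$\mathrm H_\ell\le C_{\rm err}\,\eta_\bullet(u_\bullet^\star)\quad\text{and}\quad \mathrm Z_\ell\le C_{\rm err}\,\zeta_\bullet(z_\bullet^\star)$$
for every mesh $\mathcal T_\bullet$ with $C_{\rm inst}(\#\mathcal T_\bullet-\#\mathcal T_0)\le\#\mathcal T_\ell-\#\mathcal T_0$. Here $\eta_\bullet$ and $\zeta_\bullet$ are the residual estimators on $\mathcal T_\bullet$.

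Three difficulties arise.

First, large $\theta$ requires that almost all of the estimator sits on few elements. This property, *estimator concentration*, and its role in the optimality proof are due to [DS26], where it is derived from fractional Sobolev stability of the Ritz projection. We prove it for general operators by a different argument. It applies the linear convergence theory of AFEM to an auxiliary problem and then uses duality.

Second, the classical comparison argument charges all bisections of a competing mesh on every level. We charge only those that the algorithm itself performs during a bounded number of subsequent estimator reductions. The resulting sum telescopes. This relies on an estimate for the common coarsening of two meshes, a weak form of the lower diamond estimate of [DKS16].

Third, goal-oriented marking may neglect one of the two problems for many levels. The waiting lists prevent this.

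Section 2 fixes the setting and Section 3 states the algorithm. Section 4 proves estimator concentration. Sections 5 and 6 treat optimal complexity and instance optimality. Section 7 summarizes the results and their limits.

## 2. Setting

### 2.1. Continuous model problem

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain with a conforming simplicial triangulation $\mathcal T_0$. With the $L^2(\Omega)$ scalar product $\langle\cdot,\cdot\rangle$, set
$$a(v,w):=\langle\boldsymbol A\nabla v,\nabla w\rangle,\qquad b(v,w):=a(v,w)+\langle\boldsymbol b\cdot\nabla v+cv,w\rangle,$$
$$F(v):=\langle f,v\rangle+\langle\boldsymbol f,\nabla v\rangle,\qquad G(v):=\langle g,v\rangle+\langle\boldsymbol g,\nabla v\rangle.$$
The matrix $\boldsymbol A$ is symmetric, uniformly positive definite, and $W^{1,\infty}$ on each $T\in\mathcal T_0$. The functions $\boldsymbol b$, $\operatorname{div}\boldsymbol b$, and $c$ belong to $L^\infty(\Omega)$. We assume $f,g\in L^2(\Omega)$ and that $\boldsymbol f,\boldsymbol g$ are $H^1$ on each $T\in\mathcal T_0$. For $\|v\|_a:=a(v,v)^{1/2}$, we assume
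$$|b(v,w)|\le L\|v\|_a\|w\|_a\quad\text{and}\quad b(v,v)\ge\alpha\|v\|_a^2\qquad\text{with }\alpha>0.$$

The dual problem is a primal problem with coefficients $(\boldsymbol A,-\boldsymbol b,c-\operatorname{div}\boldsymbol b)$ and data $(g,\boldsymbol g)$. Hence every primal statement below has a dual counterpart, which we use without separate proof.

Generic constants $C$, and those hidden in $\lesssim$ and $\simeq$, depend only on $\mathcal T_0$, the polynomial degree, the coefficients, and the parameters of the algorithm and its solvers. They never depend on $F$, $G$, or the initial guesses.

### 2.2. Mesh refinement

We use newest-vertex bisection and assume that $\mathcal T_0$ is admissible in the sense of [Ste08]. Let $\mathbb T$ be the set of its conforming refinements. The generation $\operatorname{gen}(T)$ is the number of bisections leading from $\mathcal T_0$ to $T$, and $h_T:=|T|^{1/d}$.

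For $\mathcal T_H\in\mathbb T$, let $\mathcal B_H$ be the set of simplices that were bisected to create $\mathcal T_H$. Then $\#\mathcal B_H=\#\mathcal T_H-\#\mathcal T_0$. We write $\mathcal T_H\le\mathcal T_h$ if $\mathcal B_H\subseteq\mathcal B_h$, in which case $\mathcal T_H\setminus\mathcal T_h\subseteq\mathcal B_h\setminus\mathcal B_H$. The following properties hold with some fixed $n_0\in\mathbb N$.

**(R1)** The meshes are uniformly shape regular, with $\operatorname{diam}T\simeq h_T\simeq2^{-\operatorname{gen}(T)/d}$. The generations of touching elements of a mesh differ by at most $n_0$ [Ste08].

**(R2)** The overlay $\mathcal T_H\vee\mathcal T_{H'}$, whose set of bisected simplices is $\mathcal B_H\cup\mathcal B_{H'}$, belongs to $\mathbb T$. For $\mathcal M\subseteq\mathcal T_H$, the mesh $\mathtt{refine}(\mathcal T_H,\mathcal M)$ is the least $\mathcal T_h\ge\mathcal T_H$ with $\mathcal M\subseteq\mathcal B_h$ [Ste08, CKNS08].

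**(R3)** Each element of $\mathtt{refine}(\mathcal T_H,\mathcal M)$ arises from an element of $\mathcal T_H$ by at most $n_0$ bisections [GSS14]. Each $T'\in\mathtt{refine}(\mathcal T_H,\{T\})\setminus\mathcal T_H$ satisfies $\operatorname{gen}(T')\le\operatorname{gen}(T)+n_0$ and $\operatorname{dist}(T,T')\lesssim2^{-\operatorname{gen}(T')/d}$ [Ste08, Theorems 5.1 and 5.2].

**(R4)** If $\mathcal T_{i+1}=\mathtt{refine}(\mathcal T_i,\mathcal M_i)$ for $0\le i<\ell$, then $\#\mathcal B_\ell\le C_{\rm mesh}\sum_{i<\ell}\#\mathcal M_i$ [BDD04, Ste08].

### 2.3. Finite element discretization and discrete goal

Let $\mathcal X_H\subset\mathcal X$ consist of the continuous $\mathcal T_H$-piecewise polynomials of degree at most $p\in\mathbb N$. The Galerkin projection $P_H\colon\mathcal X\to\mathcal X_H$ is defined by $b(w-P_Hw,v_H)=0$ for all $v_H\in\mathcal X_H$. It satisfies
$$\|P_Hw\|_a\lesssim\|w\|_a\quad\text{and}\quad\|w-P_Hw\|_a\lesssim\min_{v_H\in\mathcal X_H}\|w-v_H\|_a.\tag{2.1}$$
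We write $u_H^\star:=P_Hu^\star$ and $z_H^\star$ for the discrete dual solution. For $u_H,z_H\in\mathcal X_H$, the discrete goal $G_H(u_H,z_H):=G(u_H)+F(z_H)-b(u_H,z_H)$ obeys
$$|G(u^\star)-G_H(u_H,z_H)|=|b(u^\star-u_H,z^\star-z_H)|\le L\|u^\star-u_H\|_a\|z^\star-z_H\|_a.\tag{2.2}$$

We need two approximation results. By [Vee16], all $v\in\mathcal X$ satisfy
$$\min_{v_H\in\mathcal X_H}\|\nabla(v-v_H)\|_{L^2(\Omega)}^2\lesssim\sum_{T\in\mathcal T_H}\min_{\pi\in\mathbb P_p}\|\nabla(v-\pi)\|_{L^2(T)}^2.\tag{2.3}$$
Next, set $\|w\|_{\mathcal T_H}^2:=\sum_{T\in\mathcal T_H}\big(h_T^{-2}\|w\|_{L^2(T)}^2+\|\nabla w\|_{L^2(T)}^2\big)$. For $\mathcal T_H\le\mathcal T_h$, there is an operator $J\colon\mathcal X_h\to\mathcal X_H$ with
$$\|v-Jv\|_{\mathcal T_H}\lesssim\|v\|_a\quad\text{and}\quad v-Jv=0\text{ on all }T\in\mathcal T_H\cap\mathcal T_h.\tag{2.4}$$
Indeed, take a Scott–Zhang operator [SZ90] that vanishes at boundary nodes and averages at each interior node over an element of $\mathcal T_H\cap\mathcal T_h$ whenever the node lies in one; cf. [CKNS08, Lemma 3.6].

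### 2.4. Zarantonello iteration and algebraic solver

Fix $0<\delta<2\alpha/L^2$. For $v_H\in\mathcal X_H$, define $\Phi_H(v_H)\in\mathcal X_H$ by
$$a(\Phi_H(v_H),w_H)=a(v_H,w_H)+\delta\,[F(w_H)-b(v_H,w_H)]\qquad\text{for all }w_H\in\mathcal X_H.$$
This map has the fixed point $u_H^\star$ and contracts in $\|\cdot\|_a$ with factor $q_{\rm sym}:=[1-\delta(2\alpha-\delta L^2)]^{1/2}<1$.

The symmetric systems are solved iteratively. If $w_H^\star$ denotes the exact solution, one step $\Psi_H(w_H^\star;\cdot)$ is assumed to satisfy
$$\|w_H^\star-\Psi_H(w_H^\star;w_H)\|_a\le q_{\rm alg}\|w_H^\star-w_H\|_a\tag{2.5}$$
with a fixed $0<q_{\rm alg}<1$.

### 2.5. A posteriori error estimation

The primal indicators are
$$\eta_H(T;v_H)^2:=h_T^2\|\operatorname{div}(\boldsymbol A\nabla v_H-\boldsymbol f)-\boldsymbol b\cdot\nabla v_H-cv_H+f\|_{L^2(T)}^2+h_T\|[\![(\boldsymbol A\nabla v_H-\boldsymbol f)\cdot\boldsymbol n]\!]\|_{L^2(\partial T\cap\Omega)}^2,$$
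and $\zeta_H(T;v_H)$ are their dual counterparts. We write
$$\eta_H(\mathcal U;v_H)^2:=\sum_{T\in\mathcal U}\eta_H(T;v_H)^2,\qquad\eta_H(v_H):=\eta_H(\mathcal T_H;v_H),$$
as well as $\eta_H^\star:=\eta_H(u_H^\star)$ and $\zeta_H^\star:=\zeta_H(z_H^\star)$.

Let $\mathcal T_H\le\mathcal T_h$, $\mathcal U\subseteq\mathcal T_H\cap\mathcal T_h$, $v_H\in\mathcal X_H$, and $v_h\in\mathcal X_h$. The following axioms hold with $q_{\rm red}=2^{-1/(2d)}$ and constants independent of the data [CFPP14].

**(A1) stability:** $|\eta_h(\mathcal U;v_h)-\eta_H(\mathcal U;v_H)|\le C_{\rm stab}\|v_h-v_H\|_a$.

**(A2) reduction:** $\eta_h(\mathcal T_h\setminus\mathcal T_H;v_H)\le q_{\rm red}\,\eta_H(\mathcal T_H\setminus\mathcal T_h;v_H)$.

**(A3) reliability:** $\|u^\star-u_H^\star\|_a\le C_{\rm rel}\,\eta_H^\star$.

**(QM) quasi-monotonicity:** $\eta_h^\star\le C_{\rm mon}\,\eta_H^\star$, where $C_{\rm mon}\ge1$.

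From (A1) and (A2), one obtains
$$\eta_h(v_H)^2\le\eta_H(v_H)^2-(1-q_{\rm red}^2)\,\eta_H(\mathcal T_H\setminus\mathcal T_h;v_H)^2.\tag{2.6}$$

Let $\mathring\eta_H$ and $\mathring\zeta_H$ be the estimators for vanishing data. They satisfy (A1) and (A2). The map $\mathring\eta_H(\mathcal U;\cdot)$ is a seminorm, and
$$|\eta_H(\mathcal U;v_H)-\eta_H(\mathcal U;w_H)|\le\mathring\eta_H(\mathcal U;v_H-w_H).$$
Inverse estimates give
$$\mathring\eta_H(T;v_H)\lesssim\|v_H\|_{H^1(\omega_T)},\tag{2.7}$$
where $\omega_T$ is the union of the elements touching $T$. If $w\in\mathcal X$ vanishes outside the elements of $\mathcal U\subseteq\mathcal T_H$, then elementwise integration by parts and the trace inequality give
$$|b(v_H,w)|\lesssim\mathring\eta_H(\mathcal U;v_H)\|w\|_{\mathcal T_H}\quad\text{and}\quad|b(w,v_H)|\lesssim\mathring\zeta_H(\mathcal U;v_H)\|w\|_{\mathcal T_H}.\tag{2.8}$$

Finally, [Fei22] provides $0<\sigma<1$ with the following property.

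**(A4) quasi-orthogonality:** For every $y\in\mathcal X$ and the Galerkin projections $P^i$ of any meshes $\mathcal T^0\le\mathcal T^1\le\dots$,
$$\sum_{m=i}^{i+n}\|P^{m+1}y-P^my\|_a^2\lesssim(n+1)^{1-\sigma}\|y-P^iy\|_a^2.$$

The next lemma is the tail-summability criterion of [BFM+25] in the form that we need.

**Lemma 2.1 (criterion for R-linear convergence).** *Let $\mathcal T^0\le\mathcal T^1\le\dots$ be a finite or infinite sequence, let $y\in\mathcal X$, and let $0<q_0<1$. Suppose that numbers $a_i\ge0$ satisfy*
$$a_{i+1}\le q_0a_i+C_0\|P^{i+1}y-P^iy\|_a\quad\text{and}\quad\|y-P^iy\|_a\le C_0a_i.$$
*Then $a_{i+n}\lesssim q^na_i$, where $q<1$ and the hidden constant depend only on $q_0$, $C_0$, and $b$.*

*Proof.* By (2.1), $\|P^{m+1}y-P^my\|_a\lesssim a_i$ for $m\ge i$. The geometric series thus gives $a_m\lesssim a_i$ for all $m\ge i$.

Let $S^2:=\sum_{m=i}^{i+n}a_m^2$. The recursion and (A4) yield
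$$S\le a_i+q_0S+C(n+1)^{(1-\sigma)/2}a_i.$$
Since $(n+1)^{1/2}a_{i+n}\lesssim S$, we obtain $a_{i+n}\lesssim(n+1)^{-\sigma/2}a_i$. Hence $a_{i+n}\le a_i/2$ for a fixed $n$, and iteration concludes the proof. ∎

## 3. Adaptive algorithm

The following algorithm is that of [BBPS25].

**Algorithm 3.1 (GOAISFEM).** **Input:** $\mathcal T_0$, $p$, $0<\theta<1$, $C_{\rm mark}\ge1$, $\lambda_{\rm sym},\lambda_{\rm alg}>0$, $\delta$, and initial guesses $u_{-1},z_{-1}\in\mathcal X_0$. For $\ell=0,1,2,\dots$, perform the following steps.

**(I) SOLVE & ESTIMATE (PRIMAL).** Set $u_\ell^{0,0}:=u_\ell^{0,\underline j}:=u_\ell^{0,\star}:=u_{\ell-1}$. For $k=1,2,\dots$, do (a) and (b).

(a) Set $u_\ell^{k,0}:=u_\ell^{k-1,\underline j}$ and let $u_\ell^{k,\star}:=\Phi_\ell(u_\ell^{k,0})$, which is not computed. Compute $u_\ell^{k,j}:=\Psi_\ell(u_\ell^{k,\star};u_\ell^{k,j-1})$ and its indicators for $j=1,2,\dots$ until
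$$\|u_\ell^{k,j}-u_\ell^{k,j-1}\|_a\le\lambda_{\rm alg}\big[\lambda_{\rm sym}\eta_\ell(u_\ell^{k,j})+\|u_\ell^{k,j}-u_\ell^{k,0}\|_a\big].\tag{3.1}$$
Denote the last index by $\underline j$.

(b) Leave the $k$-loop with $\underline k:=k$ and $u_\ell:=u_\ell^{k,\underline j}$ if
$$\|u_\ell^{k,\underline j}-u_\ell^{k,0}\|_a\le\lambda_{\rm sym}\eta_\ell(u_\ell^{k,\underline j}).\tag{3.2}$$

**(II) SOLVE & ESTIMATE (DUAL).** In the same way, with separate stopping indices, compute $z_\ell^{k,j}$ and $z_\ell$.

**(III) MARK.** Find $\overline{\mathcal M}_\ell^u,\overline{\mathcal M}_\ell^z\subseteq\mathcal T_\ell$ with
$$\theta\,\eta_\ell(u_\ell)^2\le\eta_\ell(\overline{\mathcal M}_\ell^u;u_\ell)^2\quad\text{and}\quad\theta\,\zeta_\ell(z_\ell)^2\le\zeta_\ell(\overline{\mathcal M}_\ell^z;z_\ell)^2,\tag{3.3}$$
each of minimal cardinality up to the factor $C_{\rm mark}$. Let $M_\ell:=\min\{\#\overline{\mathcal M}_\ell^u,\#\overline{\mathcal M}_\ell^z\}$. Choose $\mathcal M_\ell\subseteq\mathcal T_\ell$ with $\#\mathcal M_\ell\le3M_\ell$ that contains a smaller one of the two sets.

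**(IV) REFINE.** Set $\mathcal T_{\ell+1}:=\mathtt{refine}(\mathcal T_\ell,\mathcal M_\ell)$.

**Remark 3.2.** In [FPZ16, BBPS25], $\mathcal M_\ell$ is the union of arbitrary $M_\ell$-element subsets of the two Dörfler sets. This is a special case of (III).

Conversely, (III) is an instance of that marking with $4C_{\rm mark}$ in place of $C_{\rm mark}$. Suppose, say, that $\overline{\mathcal M}_\ell^u\subseteq\mathcal M_\ell$ is the smaller set. Then $\mathcal M_\ell$ and $\mathcal M_\ell\cup\overline{\mathcal M}_\ell^z$ are primal and dual Dörfler sets, minimal up to $4C_{\rm mark}$, and $\mathcal M_\ell$ may be taken as the subset of both.

For instance optimality, we use the freedom in (III) as follows. The additional cost per level is linear in $\#\mathcal T_\ell$.

**Waiting-list rule (W).** Let $\mathcal W_{-1}^u:=\emptyset$. On level $\ell$, set $\mathcal W_\ell^u:=\mathcal W_{\ell-1}^u\cap\mathcal T_\ell$ if this set is nonempty. Otherwise, *renew* the list by $\mathcal W_\ell^u:=\overline{\mathcal M}_\ell^u$. Define $\mathcal W_\ell^z$ in the same way. Let $\mathcal M_\ell$ be the union of the smaller Dörfler set, of $\min\{M_\ell,\#\mathcal W_\ell^u\}$ elements of $\mathcal W_\ell^u$, and of $\min\{M_\ell,\#\mathcal W_\ell^z\}$ elements of $\mathcal W_\ell^z$.

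Let $\mathcal Q$ be the lexicographically ordered set of triples $(\ell,k,j)$ for which $u_\ell^{k,j}$ or $z_\ell^{k,j}$ occurs. Let $|\ell,k,j|$ be the number of predecessors of $(\ell,k,j)$, and let $\underline\ell\le\infty$ be the supremum of the levels. All loops terminate on the levels $\ell<\underline\ell$. For solver steps of linear complexity, the accumulated work is proportional to
$$\mathtt{cost}(\ell,k,j):=\sum_{\substack{(\ell',k',j')\in\mathcal Q\\|\ell',k',j'|\le|\ell,k,j|}}\#\mathcal T_{\ell'}.$$
The primal quasi-error is
$$\mathrm H_\ell^{k,j}:=\|u_\ell^\star-u_\ell^{k,j}\|_a+\|u_\ell^{k,\star}-u_\ell^{k,j}\|_a+\eta_\ell(u_\ell^{k,j}),$$
and $\mathrm Z_\ell^{k,j}$ is its dual counterpart. Both are extended to $\mathcal Q$ by their last available value. Their values at $u_\ell$ and $z_\ell$ are denoted by $\mathrm H_\ell$ and $\mathrm Z_\ell$.

To state the conditions on the parameters, set
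$$q_\theta:=[1-(1-q_{\rm red}^2)\theta]^{1/2},\qquad\overline q:=\max\{q_\theta^{1/2},(1+q_{\rm sym})/2\},\qquad\rho:=\frac{q_{\rm alg}}{1-q_{\rm alg}}.$$
The solver conditions of [BBPS25] read
$$\lambda_{\rm alg}<\frac{1-q_{\rm sym}}{4\rho}\quad\text{and}\quad\lambda_{\rm alg}\lambda_{\rm sym}\le\frac{(\overline q-q_{\rm sym})(1-\overline q)}{10\rho\,C_{\rm stab}}.\tag{3.4}$$
The only further condition that we impose is
$$\theta+\kappa^2<1,\quad\text{where}\quad\kappa:=C_{\rm stab}\,\frac{q_{\rm sym}+2\rho\lambda_{\rm alg}}{1-q_{\rm sym}}\,\lambda_{\rm sym}.\tag{3.5}$$
Condition (1.2) implies $\theta^{1/2}+\kappa<1$ and hence (3.5). For every $0<\theta<1$, both (3.4) and (3.5) hold once $\lambda_{\rm alg}$ and $\lambda_{\rm sym}$ are small enough. By Remark 3.2, the following result applies.

**Theorem 3.3 (full linear convergence [BBPS25, Section 5]).** *Under (3.4), there exist $C_{\rm lin}\ge1$ and $0<q_{\rm lin}<1$, independent of the data, such that all indices in $\mathcal Q$ with $|\ell',k',j'|\le|\ell,k,j|$ satisfy*
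$$\mathrm H_\ell^{k,j}\mathrm Z_\ell^{k,j}\le C_{\rm lin}\,q_{\rm lin}^{|\ell,k,j|-|\ell',k',j'|}\,\mathrm H_{\ell'}^{k',j'}\mathrm Z_{\ell'}^{k',j'}.$$

The next estimates are also essentially contained in [BBPS25]. We prove them to keep track of the constants.

**Lemma 3.4 (final iterates).** *Suppose (3.4) and (3.5). Let $e_\ell:=C_{\rm stab}\|u_\ell^\star-u_\ell\|_a$ and $\nu:=(1-q_\theta)/5$. For $\ell<\underline\ell$,*
$$e_\ell\le\kappa\,\eta_\ell(u_\ell),\qquad(1-\kappa)\eta_\ell(u_\ell)\le\eta_\ell^\star\le(1+\kappa)\eta_\ell(u_\ell),\qquad\mathrm H_\ell\simeq\eta_\ell^\star,\tag{3.6}$$
$$e_\ell\le q_{\rm sym}C_{\rm stab}\|u_\ell^\star-u_{\ell-1}\|_a+\nu(1-q_{\rm sym})\,\eta_\ell(u_\ell).\tag{3.7}$$

*Proof.* By (2.5) and (3.1),
$$\|u_\ell^{k,\star}-u_\ell^{k,\underline j}\|_a\le2\rho\lambda_{\rm alg}\max\big\{\lambda_{\rm sym}\eta_\ell(u_\ell^{k,\underline j}),\,\|u_\ell^{k,\underline j}-u_\ell^{k,0}\|_a\big\}.\tag{3.8}$$
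Set $E_k:=\|u_\ell^\star-u_\ell^{k,\underline j}\|_a$. For $1\le k<\underline k$, the second entry attains the maximum. Thus
$$E_k\le q_{\rm sym}E_{k-1}+2\rho\lambda_{\rm alg}(E_k+E_{k-1}),$$
and (3.4) gives $E_k\le E_{k-1}$. For $k=\underline k$, the first entry attains the maximum, so
$$E_{\underline k}\le q_{\rm sym}E_{\underline k-1}+2\rho\lambda_{\rm alg}\lambda_{\rm sym}\eta_\ell(u_\ell).$$
Inserting $E_{\underline k-1}\le E_0$ proves (3.7), because (3.4) implies $2\rho\lambda_{\rm alg}\lambda_{\rm sym}C_{\rm stab}\le\nu(1-q_{\rm sym})$. Inserting instead $E_{\underline k-1}\le E_{\underline k}+\lambda_{\rm sym}\eta_\ell(u_\ell)$, which follows from (3.2), proves the first estimate in (3.6). The other two follow from (A1) and (3.8). ∎

## 4. Estimator concentration

This section is independent of the algorithm. Its result extends [DS26] from the Laplacian to the operators of Section 2.1.

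**Proposition 4.1 (estimator concentration).** *For every $\varepsilon>0$ there exists $C_\varepsilon>0$, independent of the data, with the following property. For all $\mathcal T_H\le\mathcal T_h$ there is a set $\mathcal S\subseteq\mathcal T_H$ with*
$$\#\mathcal S\le C_\varepsilon\,\#(\mathcal T_H\setminus\mathcal T_h)\quad\text{and}\quad\eta_H(\mathcal T_H\setminus\mathcal S;u_H^\star)\le\eta_h^\star+\varepsilon\,\eta_H^\star.$$

The proof rests on three lemmas. In the first two, $\mathcal R\subseteq\mathcal T_H$ is a nonempty set of elements of generation at most $m$.

**Lemma 4.2 (a coarse mesh containing given elements).** *There exists $\mathcal T^0\le\mathcal T_H$ with $\mathcal R\subseteq\mathcal T^0$ that has at most $C\#\mathcal R$ elements of each generation, and none of generation above $m+n_0$.*

*Proof.* Fix $T\in\mathcal R$. Starting from $\mathcal T_0$, repeatedly mark the element that strictly contains $T$ and refine. The marked elements lie in $\mathcal B_H$, so all these meshes are coarser than $\mathcal T_H$ by (R2). The process ends with a mesh $\mathcal T(T)$ containing $T$.

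Each $T'\in\mathcal T(T)\setminus\mathcal T_0$ was created by marking an ancestor $\widetilde T$ of $T$. By (R3) and (R1), $\operatorname{gen}(T')\le\operatorname{gen}(\widetilde T)+n_0\le m+n_0$, and $T'$ lies within distance $C2^{-\operatorname{gen}(T')/d}$ of a fixed point of $T$. Comparing volumes shows that $\mathcal T(T)$ has boundedly many elements of each generation.

Let $\mathcal T^0$ be the overlay of all $\mathcal T(T)$ with $T\in\mathcal R$. Each of its elements belongs to one of these meshes. Moreover, $\mathcal T(T)\le\mathcal T^0\le\mathcal T_H$ implies $T\in\mathcal T^0$. ∎

We call $y\in\mathcal X_H$ *harmonic off $\mathcal R$* if $b(y,v)=0$ for all $v\in\mathcal X_H$ that vanish on the elements of $\mathcal R$.

**Lemma 4.3 (decay of discrete harmonic functions).** *There exist $0<q<1$, independent of $\mathcal T_H$ and $\mathcal R$, and sets $\mathcal N_r(\mathcal R)\subseteq\mathcal T_H$ for $r\in\mathbb N_0$, with the following properties.*

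*(i) $\mathcal N_r(\mathcal R)$ has at most $C2^{n_0r}\#\mathcal R$ elements of each generation, and none of generation above $m+n_0(r+1)$.*

*(ii) If $y$ is harmonic off $\mathcal R$, then $\mathring\eta_H(\mathcal T_H\setminus\mathcal N_r(\mathcal R);y)\lesssim q^r\|y\|_a$.*

*(iii) For such $y$ and all $n\in\mathbb Z$, it holds that $\mathring\eta_H(\{T\in\mathcal T_H:\operatorname{gen}(T)\ge n\};y)\lesssim q^{n-m}\|y\|_a$.*

*Proof.* The proof consists of three steps.

**Step 1 (auxiliary meshes).** Take $\mathcal T^0$ from Lemma 4.2 and define
$$\mathcal T^{r+1}:=\mathtt{refine}(\mathcal T^r,\mathcal T^r\setminus\mathcal T_H),\qquad\mathcal N_r(\mathcal R):=\mathcal T^r\cap\mathcal T_H.$$
By (R2), $\mathcal T^r\le\mathcal T_H$ for all $r$. Consequently,
$$\mathcal R\subseteq\mathcal T^r\cap\mathcal T_H,\qquad\mathcal T^r\setminus\mathcal T^{r+1}=\mathcal T^r\setminus\mathcal T_H,\qquad\mathcal T^{r+1}\setminus\mathcal T_H\subseteq\mathcal T^{r+1}\setminus\mathcal T^r.\tag{4.1}$$
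By (R3), each element of $\mathcal T^r$ arises from $\mathcal T^0$ by at most $n_0r$ bisections. Hence Lemma 4.2 proves (i).

**Step 2 (linear convergence).** Let $P^r$ and $\mathring\eta^r$ be the Galerkin projection and the homogeneous estimator on $\mathcal T^r$. Set
$$y^r:=P^ry\quad\text{and}\quad a_r:=\mathring\eta^r(\mathcal T^r\setminus\mathcal T_H;y^r).$$
By (4.1), (A1), and (A2),
$$a_{r+1}\le q_{\rm red}\,a_r+C_{\rm stab}\|y^{r+1}-y^r\|_a.$$
Let $v:=y-y^r$ and $w:=v-Jv\in\mathcal X_H$, with $J$ from (2.4) for the pair $\mathcal T^r\le\mathcal T_H$. Then $w$ vanishes on $\mathcal T^r\cap\mathcal T_H\supseteq\mathcal R$, so $b(y,w)=0$. Galerkin orthogonality, (2.8), and (2.4) give
$$\alpha\|v\|_a^2\le b(v,v)=b(v,w)=-b(y^r,w)\lesssim a_r\|v\|_a.$$
Thus $\|y-y^r\|_a\lesssim a_r$. Lemma 2.1 yields $a_r\lesssim q^ra_0$, and $a_0\lesssim\|y\|_a$ by (2.7) and (2.1).

**Step 3 (conclusion).** By (A1) and (A2),
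$$\mathring\eta_H(\mathcal T_H\setminus\mathcal T^r;y)\le q_{\rm red}\,a_r+C_{\rm stab}\|y-y^r\|_a\lesssim q^r\|y\|_a,$$
which is (ii). For $n\le m+n_0$, claim (iii) follows from (2.7). Otherwise, apply (i) and (ii) with the largest $r$ such that $m+n_0(r+1)<n$. Since $r\ge(n-m)/n_0-2$, this proves (iii) after replacing $q$ by $q^{1/n_0}$. ∎

We take the same $q$ for the primal and the dual version of Lemma 4.3. Part (iii) controls the influence of coarse sources on fine elements. Duality gives the reverse direction.

**Lemma 4.4 (localization of the Galerkin projection).** *Let $\mathcal R\subseteq\mathcal T_H$ be arbitrary and let $r\in\mathbb N$. There is a set $\mathcal S_r\subseteq\mathcal T_H$ with $\#\mathcal S_r\lesssim r\,2^{n_0r}\#\mathcal R$ such that every $w\in\mathcal X$ vanishing outside the elements of $\mathcal R$ satisfies*
$$\mathring\eta_H(\mathcal T_H\setminus\mathcal S_r;P_Hw)\lesssim q^{r/2}\|w\|_{\mathcal T_H}.$$

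*Proof.* The proof consists of three steps.

**Step 1 (splitting by generation).** Assign to each vertex of $\mathcal T_H$ the largest generation of an element containing it. Let $\chi_m$ be the sum of the piecewise affine hat functions of all vertices of generation $m$, including boundary vertices. Set $w_m:=\chi_mw$, so that $w=\sum_mw_m$.

Let $\mathcal R_m$ consist of those $T\in\mathcal R$ that have a vertex of generation $m$. Then $w_m$ vanishes outside $\mathcal R_m$, and the generations in $\mathcal R_m$ lie between $m-n_0$ and $m$. Each element belongs to at most $d+1$ of these sets, and $|\nabla\chi_m|\lesssim h_T^{-1}$ on $T$. Therefore
$$\sum_m\#\mathcal R_m\le(d+1)\#\mathcal R\quad\text{and}\quad\sum_m\|w_m\|_{\mathcal T_H}^2\lesssim\|w\|_{\mathcal T_H}^2.\tag{4.2}$$
From now on, consider only $m$ with $\mathcal R_m\ne\emptyset$. The function $y_m:=P_Hw_m$ is harmonic off $\mathcal R_m$, and $\|y_m\|_a\lesssim\|w_m\|_{\mathcal T_H}$.

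**Step 2 (decay across generations).** Let $\mathcal G_n:=\{T\in\mathcal T_H:\operatorname{gen}(T)=n\}$. We claim that
$$\mathring\eta_H(\mathcal G_n;y_m)\lesssim q^{|n-m|}\|w_m\|_{\mathcal T_H}.\tag{4.3}$$
For $n\ge m$, this is Lemma 4.3(iii).

Let $n<m$ and $\mathcal G_n\ne\emptyset$. Let $\mathcal K$ be the set of elements of generation at most $n+n_0$, and let $\omega$ be their union. By (2.7) and (R1), $\mathring\eta_H(\mathcal G_n;y_m)\lesssim\|y_m\|_{H^1(\omega)}$. Define $\phi\in\mathcal X_H$ by
$$b(v,\phi)=(v,y_m)_{H^1(\omega)}\qquad\text{for all }v\in\mathcal X_H.$$
Then $\|\phi\|_a\lesssim\|y_m\|_{H^1(\omega)}$, and $\phi$ is harmonic off $\mathcal K$ for the dual problem. Hence (2.8) and the dual version of Lemma 4.3(iii) give
$$\|y_m\|_{H^1(\omega)}^2=b(y_m,\phi)=b(w_m,\phi)\lesssim\mathring\zeta_H(\mathcal R_m;\phi)\,\|w_m\|_{\mathcal T_H}\lesssim q^{m-n-2n_0}\|y_m\|_{H^1(\omega)}\|w_m\|_{\mathcal T_H}.$$
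This proves (4.3).

**Step 3 (summation).** Define
$$\mathcal S_r:=\bigcup_m\{T\in\mathcal N_r(\mathcal R_m):\operatorname{gen}(T)\ge m-r\}.$$
Lemma 4.3(i) and (4.2) prove the bound on $\#\mathcal S_r$.

If $|n-m|\le r$, then $\mathcal G_n\setminus\mathcal S_r$ is disjoint from $\mathcal N_r(\mathcal R_m)$, and Lemma 4.3(ii) applies. Otherwise, we use (4.3). In both cases,
$$\mathring\eta_H(\mathcal G_n\setminus\mathcal S_r;y_m)\lesssim q^{\max\{r,|n-m|\}}\|w_m\|_{\mathcal T_H}\le q^{r/2}q^{|n-m|/2}\|w_m\|_{\mathcal T_H}.$$
The triangle inequality, Young's inequality for convolutions, and (4.2) yield
$$\mathring\eta_H(\mathcal T_H\setminus\mathcal S_r;P_Hw)^2\lesssim q^r\sum_n\Big(\sum_mq^{|n-m|/2}\|w_m\|_{\mathcal T_H}\Big)^2\lesssim q^r\|w\|_{\mathcal T_H}^2.\qquad∎$$

*Proof of Proposition 4.1.* As in [DS26], we represent $v:=u_h^\star-u_H^\star$ through a locally supported function. By (2.4), $w:=v-Jv$ vanishes outside $\mathcal R:=\mathcal T_H\setminus\mathcal T_h$. By (2.4), (2.1), and (A3),
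$$\|w\|_{\mathcal T_H}\lesssim\|v\|_a\lesssim\eta_H^\star.$$
Since $P_Hv=0$, we have $Jv=-P_Hw$ and hence $u_h^\star=u_H^\star-P_Hw+w$.

Let $\mathcal S$ consist of $\mathcal S_r$ and all elements that touch an element of $\mathcal R$. For $T\in\mathcal T_H\setminus\mathcal S$, the two meshes agree on $\omega_T$, and $w$ vanishes there. Thus $\eta_H(T;u_H^\star-P_Hw)=\eta_h(T;u_h^\star)$. Lemma 4.4 gives
$$\eta_H(\mathcal T_H\setminus\mathcal S;u_H^\star)\le\eta_h^\star+\mathring\eta_H(\mathcal T_H\setminus\mathcal S;P_Hw)\le\eta_h^\star+Cq^{r/2}\eta_H^\star.$$
It remains to choose $r$ with $Cq^{r/2}\le\varepsilon$. ∎

## 5. Optimal complexity of Algorithm 3.1

For $s>0$, define
$$\|u^\star\|_{\mathbb A_s}:=\sup_{n\in\mathbb N_0}(n+1)^s\min\{\eta_\bullet^\star:\mathcal T_\bullet\in\mathbb T,\ \#\mathcal B_\bullet\le n\},$$
and define $\|z^\star\|_{\mathbb A_t}$ analogously. Rule (W) is not needed in this section.

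**Theorem 5.1 (optimal complexity for every bulk parameter).** *Let $0<\theta<1$ and suppose (3.4) and (3.5). Let $s,t>0$ be such that $\|u^\star\|_{\mathbb A_s}$ and $\|z^\star\|_{\mathbb A_t}$ are finite. Then*
$$\sup_{(\ell,k,j)\in\mathcal Q}\mathtt{cost}(\ell,k,j)^{s+t}\,\mathrm H_\ell^{k,j}\mathrm Z_\ell^{k,j}\le C_{\rm opt}\max\{\|u^\star\|_{\mathbb A_s}\|z^\star\|_{\mathbb A_t},\,\mathrm H_0^{0,0}\mathrm Z_0^{0,0}\}.$$
*The constant $C_{\rm opt}$ depends on $s+t$, but not on $F$, $G$, or the initial guesses.*

The proof uses the following version of the extended comparison lemma of [DS26] for inexact solves.

**Lemma 5.2 (comparison lemma).** *Suppose (3.4) and (3.5). There exist $c_{\rm cmp},C_{\rm cmp}>0$ such that, for $\ell<\underline\ell$ and $\mathcal T_h\ge\mathcal T_\ell$,*
$$\eta_h^\star\le c_{\rm cmp}\,\eta_\ell^\star\quad\text{implies}\quad\#\overline{\mathcal M}_\ell^u\le C_{\rm cmp}\,\#(\mathcal B_h\setminus\mathcal B_\ell).$$

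*Proof.* Set $c_{\rm cmp}:=\varepsilon:=((1-\theta)^{1/2}-\kappa)/4>0$ and take $\mathcal S$ from Proposition 4.1. By (A1) and (3.6),
$$\eta_\ell(\mathcal T_\ell\setminus\mathcal S;u_\ell)\le2\varepsilon\,\eta_\ell^\star+\kappa\,\eta_\ell(u_\ell)\le(4\varepsilon+\kappa)\,\eta_\ell(u_\ell)=(1-\theta)^{1/2}\eta_\ell(u_\ell).$$
So $\mathcal S$ satisfies the primal criterion in (3.3), and $\#\overline{\mathcal M}_\ell^u\le C_{\rm mark}\#\mathcal S$. ∎

*Proof of Theorem 5.1.* We follow the standard argument [Ste07, MS09, BBPS25]. Abbreviate $r:=s+t$, and let $K$ be the maximum on the right-hand side of the claim. For $\tau>0$, set
$$N(\tau):=\inf\{\#\mathcal B_\bullet:\mathcal T_\bullet\in\mathbb T,\ \eta_\bullet^\star\zeta_\bullet^\star\le\tau\}.\tag{5.1}$$

**Step 1 (marked elements).** Let $n:=\lfloor(C_{\rm mon}^2K/\tau)^{1/r}\rfloor$. Overlay the best primal and the best dual mesh with at most $n$ bisections. By (QM), the estimator product on the overlay is at most $C_{\rm mon}^2K(n+1)^{-r}\le\tau$. Hence $N(\tau)\lesssim(K/\tau)^{1/r}$.

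Let $i<\underline\ell$ with $\eta_i^\star\zeta_i^\star>0$, and set $c_1:=c_{\rm cmp}/C_{\rm mon}$. If $\eta_\bullet^\star\zeta_\bullet^\star\le c_1^2\eta_i^\star\zeta_i^\star$, then $\eta_\bullet^\star\le c_1\eta_i^\star$ or $\zeta_\bullet^\star\le c_1\zeta_i^\star$. The primal or dual version of Lemma 5.2, applied to $\mathcal T_i\vee\mathcal T_\bullet$, gives
$$M_i\le C_{\rm cmp}\,N(c_1^2\eta_i^\star\zeta_i^\star)\lesssim\big(K/(\eta_i^\star\zeta_i^\star)\big)^{1/r}.$$

**Step 2 (summation).** Let $(\ell,k,j)\in\mathcal Q$ with $\Delta:=\mathrm H_\ell^{k,j}\mathrm Z_\ell^{k,j}>0$. Theorem 3.3 and (3.6) give $\Delta\lesssim K$ and $\Delta\lesssim q_{\rm lin}^{\ell-i}\eta_i^\star\zeta_i^\star$ for $i<\ell$. With (R4) and Step 1,
$$\#\mathcal T_\ell\le\#\mathcal T_0+3C_{\rm mesh}\sum_{i<\ell}M_i\lesssim(K/\Delta)^{1/r}.$$
Apply this bound to all preceding indices. Theorem 3.3 and the geometric series then yield $\mathtt{cost}(\ell,k,j)\lesssim(K/\Delta)^{1/r}$. ∎

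## 6. Instance optimality of Algorithm 3.1

Throughout this section, let $0<\theta<1$, suppose (3.4) and (3.5), and let the marking follow rule (W).

**Theorem 6.1 (instance optimality).** *There exist $C_{\rm inst},C_{\rm err}>0$, independent of $F$, $G$, and the initial guesses, with the following property. If $\ell<\underline\ell$ and $\mathcal T_\bullet\in\mathbb T$ satisfy*
$$C_{\rm inst}\,(\#\mathcal T_\bullet-\#\mathcal T_0)\le\#\mathcal T_\ell-\#\mathcal T_0,\tag{6.1}$$
*then*
$$\mathrm H_\ell\le C_{\rm err}\,\eta_\bullet^\star\quad\text{and}\quad\mathrm Z_\ell\le C_{\rm err}\,\zeta_\bullet^\star.\tag{6.2}$$
*In particular, any two meshes $\mathcal T_\bullet,\mathcal T_\circ$ that satisfy (6.1) obey*
$$|G(u^\star)-G_\ell(u_\ell,z_\ell)|\lesssim\eta_\bullet^\star\,\zeta_\circ^\star.$$

The estimator $\eta_\bullet^\star$ is equivalent to the energy error plus oscillations [CKNS08, CFPP14]. Thus (6.2) is instance optimality for the total error, for both problems on one sequence of meshes. The proof needs three lemmas.

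**Lemma 6.2 (common coarsening).** *For $\mathcal T_H,\mathcal T_{H'}\in\mathbb T$, there is a mesh $\mathcal T_\wedge=\mathcal T_H\wedge\mathcal T_{H'}\in\mathbb T$ with*
$$\mathcal B_\wedge\subseteq\mathcal B_H\cap\mathcal B_{H'}\quad\text{and}\quad\eta_\wedge^\star\le C_\wedge(\eta_H^\star+\eta_{H'}^\star).$$

*Proof.* Let $\mathcal T_\wedge$ be the overlay of the finitely many meshes that are coarser than both given ones. Suppose that some $T\in\mathcal T_\wedge$ belongs to neither given mesh. Then $T\in\mathcal B_H\cap\mathcal B_{H'}$, and $\mathtt{refine}(\mathcal T_\wedge,\{T\})$ is coarser than both by (R2). This contradicts the definition of $\mathcal T_\wedge$. Hence $\mathcal T_\wedge\subseteq\mathcal T_H\cup\mathcal T_{H'}$.

On each $T\in\mathcal T_\wedge$, one of $u_H^\star$ and $u_{H'}^\star$ is therefore a polynomial. By (2.1), (2.3), and (A3),
$$\|u^\star-u_\wedge^\star\|_a\lesssim\|u^\star-u_H^\star\|_a+\|u^\star-u_{H'}^\star\|_a\lesssim\eta_H^\star+\eta_{H'}^\star.$$
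Stability (A1) now gives
$$\eta_\wedge(\mathcal T_\wedge\cap\mathcal T_H;u_\wedge^\star)\le\eta_H^\star+C_{\rm stab}\|u_H^\star-u_\wedge^\star\|_a\lesssim\eta_H^\star+\eta_{H'}^\star.$$
The same bound holds on $\mathcal T_\wedge\cap\mathcal T_{H'}$, and the two sets cover $\mathcal T_\wedge$. ∎

Let $0=\ell_0<\ell_1<\dots$ be the levels on which the primal list is renewed. Between two renewals, $\mathcal W_\ell^u=\overline{\mathcal M}_{\ell_i}^u\cap\mathcal T_\ell$. Hence
$$\overline{\mathcal M}_{\ell_i}^u\cap\mathcal T_{\ell_{i+1}}=\emptyset.\tag{6.3}$$
Theorem 3.3 concerns only the product of the two quasi-errors. The next lemma treats a single factor.

**Lemma 6.3 (linear convergence along renewals).** *There exists $0<q_{\rm ren}<1$ such that $\eta_{\ell_{i+n}}^\star\lesssim q_{\rm ren}^n\,\eta_{\ell_i}^\star$ whenever $\ell_{i+n}$ exists.*

*Proof.* The proof consists of three steps.

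**Step 1 (solver error).** Fix $\ell<\ell'<\underline\ell$ and set $D:=\|u_{\ell'}^\star-u_\ell^\star\|_a$. For $\ell\le m\le\ell'$, we have $u_m^\star=P_mu_{\ell'}^\star$, so (2.1) gives $\|u_{\ell'}^\star-u_m^\star\|_a\lesssim D$. With (A1) and (2.6), it follows that
$$\eta_m^\star\le\eta_\ell^\star+CD.\tag{6.4}$$
Insert $\eta_m(u_m)\le\eta_m^\star+e_m$ into (3.7). For $\ell<m\le\ell'$, this yields
$$e_m\le q_1e_{m-1}+(1-q_1)\frac{\nu}{1-\nu}\,\eta_\ell^\star+CD,\quad\text{where}\quad q_1:=\frac{q_{\rm sym}}{1-\nu(1-q_{\rm sym})}<1.$$
Note that $\nu/(1-\nu)\le(1-q_\theta)/4$ and, by (3.6), $e_\ell\le\frac{\kappa}{1-\kappa}\eta_\ell^\star$. Choose $n_1\in\mathbb N$ with $q_1^{n_1}\frac{\kappa}{1-\kappa}\le(1-q_\theta)/8$. Iterating the recursion gives
$$e_m\le\tfrac38(1-q_\theta)\,\eta_\ell^\star+CD\qquad\text{for }\ell+n_1\le m\le\ell'.\tag{6.5}$$

**Step 2 (perturbed contraction).** Take $\ell=\ell_i$, $m=\ell_{i+n_1}$, and $\ell'=\ell_{i+n_1+1}$. By (6.3), (3.3), and (2.6), we have $\eta_{\ell'}(u_m)\le q_\theta\,\eta_m(u_m)$. With (A1), (6.4), and (6.5),
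$$\eta_{\ell'}^\star\le\eta_{\ell'}(u_m)+e_m+CD\le q_\theta\,\eta_m^\star+2e_m+CD\le\frac{3+q_\theta}{4}\,\eta_\ell^\star+CD.$$

**Step 3 (conclusion).** By Step 2 and (A3), Lemma 2.1 applies with $y=u^\star$ to the levels $\ell_{i+r(n_1+1)}$, $r=0,1,\dots$ The renewal levels in between are covered by (QM). ∎

**Lemma 6.4 (telescoping bound).** *There exist $c_{\rm tel},C_{\rm tel}>0$ such that, for $\ell<\underline\ell$ and $\mathcal T_\bullet\in\mathbb T$,*
$$\eta_\bullet^\star\le c_{\rm tel}\,\eta_\ell^\star\quad\text{implies}\quad\#\mathcal B_{\ell+1}\le C_{\rm tel}\,\#\mathcal B_\bullet.$$

*Proof.* Let $\ell_0,\dots,\ell_I$ be the renewal levels up to $\ell$. They split $\{0,\dots,\ell\}$ into intervals $\mathcal I_0,\dots,\mathcal I_I$, where $\mathcal I_i$ starts at $\ell_i$. Define the nondecreasing sequence
$$\beta_i:=\#(\mathcal B_\bullet\cap\mathcal B_{\ell_i})\quad\text{for }i\le I,\qquad\beta_i:=\#\mathcal B_\bullet\quad\text{for }i>I.$$
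The proof consists of three steps.

**Step 1 (marked elements in one interval).** Suppose that $m$ and $m+1$ both lie in $\mathcal I_i$. Then the list was not exhausted on level $m$, so at least $M_m$ of its elements were refined. Thus $\#\mathcal W_{m+1}^u\le\#\mathcal W_m^u-M_m$. The list starts as $\overline{\mathcal M}_{\ell_i}^u$, and $M_m\le\#\overline{\mathcal M}_m^u$ holds on the last level of $\mathcal I_i$. Therefore
$$\sum_{m\in\mathcal I_i}M_m\le2\max_{m\in\mathcal I_i}\#\overline{\mathcal M}_m^u.\tag{6.6}$$

**Step 2 (comparison mesh).** Let $m\in\mathcal I_i$ and $n\in\mathbb N$. Define
$$\mathcal T_h:=\begin{cases}\mathcal T_m\vee(\mathcal T_\bullet\wedge\mathcal T_{\ell_{i+n}})&\text{if }i+n\le I,\\ \mathcal T_m\vee\mathcal T_\bullet&\text{otherwise.}\end{cases}$$
In the first case, $\mathcal B_h\setminus\mathcal B_m\subseteq\mathcal B_\bullet\cap(\mathcal B_{\ell_{i+n}}\setminus\mathcal B_{\ell_i})$. In the second case, $\mathcal B_h\setminus\mathcal B_m\subseteq\mathcal B_\bullet\setminus\mathcal B_{\ell_i}$. Either way,
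$$\#(\mathcal B_h\setminus\mathcal B_m)\le\beta_{i+n}-\beta_i.$$

By (QM), $\eta_\bullet^\star\le c_{\rm tel}C_{\rm mon}\eta_m^\star$. If $i+n\le I$, then Lemma 6.3 and (QM) give
$$\eta_{\ell_{i+n}}^\star\lesssim q_{\rm ren}^{n-1}\eta_{\ell_{i+1}}^\star\lesssim q_{\rm ren}^{n-1}\eta_m^\star.$$
With (QM) and Lemma 6.2, both cases lead to
$$\eta_h^\star\le C\,(c_{\rm tel}+q_{\rm ren}^{n-1})\,\eta_m^\star.$$
Fix $c_{\rm tel}$ and $n$ such that this factor is at most $c_{\rm cmp}$. This choice does not depend on $\ell$, $m$, or $\mathcal T_\bullet$. Lemma 5.2 then shows
$$\#\overline{\mathcal M}_m^u\le C_{\rm cmp}(\beta_{i+n}-\beta_i).\tag{6.7}$$

**Step 3 (summation).** Since $0\le\beta_i\le\#\mathcal B_\bullet$, telescoping gives $\sum_{i=0}^I(\beta_{i+n}-\beta_i)\le n\,\#\mathcal B_\bullet$. Hence (R4), (6.6), and (6.7) yield
$$\#\mathcal B_{\ell+1}\le3C_{\rm mesh}\sum_{m=0}^\ell M_m\le6n\,C_{\rm mesh}C_{\rm cmp}\,\#\mathcal B_\bullet.\qquad∎$$

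*Proof of Theorem 6.1.* Set $C_{\rm inst}:=2C_{\rm tel}$ and suppose (6.1). If $\mathcal T_\bullet=\mathcal T_0$, then (QM) gives $\eta_\ell^\star\le C_{\rm mon}\eta_\bullet^\star$. Otherwise,
$$C_{\rm tel}\#\mathcal B_\bullet<\#\mathcal B_\ell\le\#\mathcal B_{\ell+1},$$
and Lemma 6.4 forces $c_{\rm tel}\eta_\ell^\star<\eta_\bullet^\star$. With (3.6), this proves the primal estimate in (6.2). Rule (W) treats both problems alike, so the dual estimate follows in the same way.

Finally, (A3) and (3.6) give $\|u^\star-u_\ell\|_a\lesssim\mathrm H_\ell$ and $\|z^\star-z_\ell\|_a\lesssim\mathrm Z_\ell$. The bound on the goal error then follows from (2.2). ∎

The first corollary bounds the work for arbitrary, not necessarily algebraic, growth of the best mesh size $N(\tau)$ from (5.1).

**Corollary 6.5 (cost without approximation classes).** *There exists $c_2>0$ such that, for all $\tau>0$,*
$$\sum_{\substack{(\ell,k,j)\in\mathcal Q\\ \mathrm H_\ell^{k,j}\mathrm Z_\ell^{k,j}>\tau}}\#\mathcal T_\ell\ \lesssim\sum_{\substack{i\in\mathbb N_0\\2^i\tau<C_{\rm lin}\mathrm H_0^{0,0}\mathrm Z_0^{0,0}}}\big[\#\mathcal T_0+N(c_22^i\tau)\big].$$

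*Proof.* Consider the indices with $2^i\tau<\mathrm H_\ell^{k,j}\mathrm Z_\ell^{k,j}\le2^{i+1}\tau$. By Theorem 3.3, their number is uniformly bounded, and there are none unless $i$ occurs on the right-hand side.

For such an index with $\ell\ge1$, Theorem 3.3 and (3.6) give $\eta_{\ell-1}^\star\zeta_{\ell-1}^\star\gtrsim2^i\tau$. For small $c_2$, every mesh with $\eta_\bullet^\star\zeta_\bullet^\star\le c_22^i\tau$ therefore satisfies the primal or the dual hypothesis of Lemma 6.4 on level $\ell-1$. Hence $\#\mathcal B_\ell\le C_{\rm tel}N(c_22^i\tau)$. ∎

The second corollary concerns the classical method without a goal, where no waiting list is needed.

**Corollary 6.6 (instance optimality of standard AFEM).** *Omit step (II) and mark $\mathcal M_\ell:=\overline{\mathcal M}_\ell^u$. Then (6.1) implies $\mathrm H_\ell\le C_{\rm err}\eta_\bullet^\star$. If step (I) is replaced by the exact solve $u_\ell:=u_\ell^\star$, then (6.1) implies $\eta_\ell^\star\le C_{\rm err}\eta_\bullet^\star$ for every $0<\theta<1$, with no further condition on the parameters.*

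*Proof.* Set $M_\ell:=\#\overline{\mathcal M}_\ell^u$. The marking then obeys (W) for the primal list, and every level is a renewal level. The proof of the primal estimate in (6.2) uses the goal only through $M_\ell\le\#\overline{\mathcal M}_\ell^u$. It uses the solver only through Lemma 3.4. For exact solves, that lemma holds with $\kappa=q_{\rm sym}=0$ and $\mathrm H_\ell:=\eta_\ell^\star$. ∎

## 7. Summary

The GOAISFEM has optimal complexity for every bulk parameter $0<\theta<1$. With waiting lists, it is also instance optimal for the primal and the dual problem at once. For standard AFEM, instance optimality holds with unmodified Dörfler marking.

Some restrictions remain. The damping and stopping parameters must still be small in the sense of Section 2.4, (3.4), and (3.5). We assume $d\ge2$ and an admissible initial mesh, although only (R1)–(R4) enter the proofs. Instance optimality refers to the mesh size, while the bound on the work in Corollary 6.5 may exceed the best mesh size by a logarithmic factor. Finally, we do not know whether Theorem 6.1 holds for every choice permitted in step (III).
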